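# Pinching to Complex Hyperbolic Space

Claude

*Autonomous unpublished manuscript*

## Section 0. Introduction.

Suppose the curvature tensor of a closed manifold is everywhere very close to that of a symmetric space $X$. Must the manifold be a quotient of $X$? For $X$ of noncompact type there are positive results when the required closeness may depend on the diameter [MR] or on the fundamental group [Be]. Without such a dependence the answer is no for real hyperbolic space. Gromov and Thurston [GT] gave the first counterexamples, Farrell and Jones [FJ1] gave exotic ones, and Ontaneda [O] showed that they occur in every cobordism class.

We study the same question for complex hyperbolic space $\mathbb{CH}^n$, normalized to have holomorphic sectional curvature $-4$. Call a metric **$\epsilon$-complex hyperbolic** if at each point some linear isometry onto a tangent space of $\mathbb{CH}^n$ carries its curvature tensor to within $\epsilon$ of the curvature tensor of $\mathbb{CH}^n$.

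This asks much more than having sectional curvatures near $[-4,-1]$, which real hyperbolic metrics also have. Metrics satisfying that weaker condition were built on exotic ball quotients by Farrell and Jones [FJ2], and by Minemyer [Mi] on the branched covers of Stover and Toledo [ST]. Negatively curved Kähler manifolds not covered by the ball are due to Mostow and Siu [MS], Deraux [D] and Stover and Toledo. Guenancia and Hamenstädt [GH] found Einstein ones. To our knowledge none of these constructions gives $\epsilon$-complex hyperbolic metrics for small $\epsilon$.

**Main Theorem.** *Let $\epsilon>0$ and let $p\ge2$ be an integer. There are closed 4-manifolds $N$, of infinitely many homotopy types, such that*

*(i) $N$ has an $\epsilon$-complex hyperbolic Riemannian metric.*

*(ii) $N$ is a $p$-fold cyclic cover of a ball quotient, branched along a totally geodesic complex curve.*

*(iii) The signature and Euler characteristic satisfy $0<3\sigma(N)<\chi(N)$.*

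The metrics have to break the symmetry of the cover.

**Addendum to Main Theorem.** *There is a universal $\epsilon_0>0$ such that no $\epsilon_0$-complex hyperbolic metric on $N$ is invariant under the deck group.*

**Corollary 1.** *For every $\epsilon>0$ there are closed $\epsilon$-complex hyperbolic 4-manifolds that are not homotopy equivalent to any locally symmetric space.*

**Proof.** We may take $\epsilon$ small, so that $N$ is negatively curved. A locally symmetric space homotopy equivalent to $N$ is then aspherical and has no $\mathbb Z^2$ in its fundamental group. So it is real hyperbolic, with $\sigma=0$, or complex hyperbolic, with $\chi=3|\sigma|$. Both contradict (iii). ∎

Deraux and Seshadri [DS] studied almost quarter-pinched Kähler metrics and their Chern numbers. Our second theorem produces such metrics on orbifolds, in every dimension.

**Theorem A.** *Let $n\ge2$ and $\epsilon>0$. There is a finite family of closed complex $n$-dimensional orbifolds with $\epsilon$-complex hyperbolic Kähler–Einstein metrics such that no nontrivial linear relation among Chern numbers holds for all of them.*

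Ball quotients have proportional Chern numbers, so some of these orbifolds are not ball quotients. Orbifold Chern numbers are rational, so we also obtain a Kähler counterpart of Ontaneda's cobordism theorem.

**Corollary 2.** *Let $n\ge2$ and $\epsilon>0$. The Chern numbers of any closed stably almost complex $2n$-manifold are those of a rational linear combination of closed $\epsilon$-complex hyperbolic Kähler–Einstein orbifolds.*

**Remark.** These results fall short of a full complex version of Riemannian hyperbolization. We obtain manifolds only for $n=2$, and their metrics are not claimed to be Kähler. We do not know whether the orbifolds of Theorem A that are not ball quotients have finite manifold covers.

We now indicate the ideas behind the two proofs.

**0.1. Dimension four.** A totally geodesic complex curve $D$ in a ball quotient has self-intersection $\chi(D)/2$. In a $p$-fold branched cover this becomes $\chi(D)/2p$. The curvature tensor detects this ratio as long as $D$ stays totally geodesic, so the cone angle cannot be smoothed gradually as in [GT].

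Instead we remove the whole tube around $D$ and insert another complex hyperbolic structure on the same disc bundle. Its core is partly complex and partly totally real. Such structures were found by Goldman, Kapovich and Leeb [GKL].

The two structures can be joined if their boundaries at infinity are contactomorphic, because the CR structure may then be changed slowly. This is the warping trick of [FJ1], [O], carried out in the asymptotic model of [Bi]. Compare the cusp deformations in [Ba]. The main work is to identify the contact structure, and to make the gluing uniform over all finite covers.

**0.2. Orbifolds.** If the curve or divisor is the mirror of a complex reflection of large order $k$, we may replace $k$ by a nearby integer. The cone angle then changes by a factor close to 1, and a small perturbation suffices. Changing orders along mirrors goes back to [MS] and [GT].

Section 1 treats ends. In Section 2 we construct the disc bundle, and in Section 3 we use it to fill branched tubes. The Main Theorem is proved in Section 4 and Theorem A in Section 5.

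## Section 1. Ends.

Let $Y$ be a closed 3-manifold with a contact form $\theta$, contact structure $\xi$ and Reeb field $T$. A metric $\gamma$ on $\xi$ is *adapted* if its area form is $\frac12|d\theta|$. We extend $\gamma$ by zero on $T$ and put
$$G(\theta,\gamma)=dr^2+e^{2r}\gamma+e^{4r}\theta^2 .$$
The sign of $\theta$ plays no role. A local $\gamma$-orthonormal frame $X_1,X_2$ of $\xi$ gives the $G$-orthonormal frame
$$e_0=\partial_r,\qquad e_1=e^{-r}X_1,\qquad e_2=e^{-r}X_2,\qquad e_3=e^{-2r}T .$$
A metric $g$ on $[r_0,\infty)\times Y$ is an *end of type* $(\theta,\gamma)$ if the functions $g(e_i,e_j)-\delta_{ij}$, and their first two derivatives along the frame, are $O(e^{-r})$.

**1.1. Branched tubes.** Let $D$ be a closed quotient of a complex line in $\mathbb{CH}^2$ by a torsion-free group of isometries. The corresponding quotient of $\mathbb{CH}^2$ is the total space of the normal bundle $\nu$ of $D$. The metric $g_D$ has curvature $-4$ and the normal connection has curvature $-2$. Hence $\deg\nu=\chi(D)/2$.

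A $p$-fold cyclic cover branched along $D$ is the $p$-th power map from a line bundle $\lambda$ with $\lambda^p=\nu$. Let $\eta$ be the induced connection form on the unit circle bundle of $\lambda$. Put $\theta=p\eta/4$ and $\gamma=g_D/4$. Then $\gamma$ is adapted, and the pulled back metric is
$$dr^2+4\cosh^2(r)\,\gamma+4\sinh^2(2r)\,\theta^2. \tag{1.1.1}$$
This is an end of type $(\theta,\gamma)$.

**1.2. Kleinian ends.** We call a compact manifold with boundary *Kleinian* if it has charts in the closed ball $\overline{\mathbb{CH}}{}^2$ with transition maps in $PU(2,1)$. Its interior is complex hyperbolic, and its boundary has a natural contact structure.

**Lemma 1.2.1.** *Let $\overline W$ be Kleinian, and let $\theta$ be any contact form for the contact structure of $Y=\partial\overline W$. In a suitable collar, the metric of the interior is an end of type $(\theta,\gamma)$ for some adapted $\gamma$.*

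**Proof.** Let $\rho$ be a defining function of $Y$. In each chart $1-|z|^2$ is $\rho$ times a smooth positive function. The metric is the complex Hessian of $-\log(1-|z|^2)$. Hence it equals
$$\frac{d\rho^2}{4\rho^2}+\frac{\vartheta^2}{\rho^2}+\frac{\mathcal L}{\rho}+\mathcal S .$$
Here $\vartheta=\frac12 d\rho\circ J$, the form $\mathcal L$ is the complex Hessian of $-\rho$, and $\mathcal S$ is smooth up to the boundary.

Rescale $\rho$ so that $\vartheta|_Y=\pm\theta$. Then $\gamma=\mathcal L|_\xi$ is adapted. Choose a collar with coordinate $\rho$ such that $\partial_\rho\in\ker\vartheta$ along $Y$. Then $\vartheta=\pm\theta+\rho\,\vartheta'$ with $\vartheta'$ smooth.

Set $\rho=e^{-2r}$. Each $g(e_i,e_j)-\delta_{ij}$ is a smooth function of $(y,e^{-r})$ that vanishes at $e^{-r}=0$. Differentiation along the frame preserves this property. ∎

**1.3. Interpolation.** Suppose $(Y,\theta)$ is a finite cover of a fixed $(Y_0,\theta_0)$. We measure tensors on $Y$ with a metric pulled back from $Y_0$. Local frames are obtained by Gram–Schmidt from a fixed finite system of frames on $Y_0$.

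**Lemma 1.3.1.** *Let $g_0,g_1$ be ends of types $(\theta,\gamma_0)$ and $(\theta,\gamma_1)$, and let $\epsilon>0$. There are $R_1<R_2$ and an $\epsilon$-complex hyperbolic metric on $[R_1,\infty)\times Y$ that equals $g_0$ near $r=R_1$ and equals $g_1$ for $r\ge R_2$.*

*The numbers $R_1,R_2$ depend only on $\epsilon$, on $r_0$, on $C^3$ bounds for $\gamma_0,\gamma_1$, and on the constants in the two estimates $O(e^{-r})$.*

**Proof.** Let $\gamma_s$ be $(1-s)\gamma_0+s\gamma_1$, rescaled so as to be adapted. Let $s(r)$ pass from 0 to 1 on $[R_1+2,R_1+2+L]$, with its first three derivatives $O(1/L)$. Consider the metric $G(\theta,\gamma_{s(r)})$, with its frame $e_i$.

We have $|d\theta(X_1,X_2)|=2$ and $[T,X_i]\in\xi$. After a choice of sign for $X_2$ this gives
$$[e_0,e_1]\approx-e_1,\quad [e_0,e_2]\approx-e_2,\quad [e_0,e_3]=-2e_3,\quad [e_1,e_2]\approx 2e_3,\quad [e_1,e_3]\approx[e_2,e_3]\approx0 .$$
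The errors, and their derivatives along the frame, are $O(1/L+e^{-r})$.

The exact relations define the solvable group $\mathbb{CH}^2$ with its left invariant metric. The curvature tensor is a universal polynomial in the structure functions of an orthonormal frame and their first derivatives. So it is within $O(1/L+e^{-r})$ of the model.

Finally use cutoffs on intervals of length one to pass from $g_0$ to $G(\theta,\gamma_0)$, and from $G(\theta,\gamma_1)$ to $g_1$. These change the curvature by $O(e^{-r})$. Take $R_1$ and $L$ large. ∎

## Section 2. A Complex Hyperbolic Disc Bundle.

The Euler number of a disc bundle will always mean the self-intersection of its zero section. Kleinian manifolds carry the complex orientation.

**Proposition 2.0.1.** *For each $p\ge2$ there is a Kleinian manifold $\overline W$ that is a closed disc bundle of Euler number $-3$ over a closed orientable surface $\Sigma$ with $\chi(\Sigma)=-6p$. The contact structure of $\partial\overline W$ is transverse to the circle fibers.*

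The construction in 2.1 and 2.2 follows [GKL]. We give it in full because the transversality, proved in 2.3, depends on it.

**2.1. The neck.** Write $\partial\mathbb{CH}^2=(\mathbb C\times\mathbb R)\cup\{\infty\}$, with coordinates $z=|z|e^{i\phi}$ and $t$. The contact form is
$$\alpha=dt+|z|^2d\phi .$$
The dilations $\delta_s(z,t)=(e^sz,e^{2s}t)$ are the transvections along the geodesic $A$ from $0$ to $\infty$. They preserve the complex line $L$ bounded by $\{z=0\}$, and the real plane $P$ bounded by $\{\operatorname{Im}z=0,\ t=0\}$.

Let $L^+\subset L$ and $P^+\subset P$ be the half planes bounded by $A$ on the sides $t>0$ and $z>0$. Orient $P$ so that $L^+$ and $P^+$ induce opposite orientations on $A$.

The quotient of $\overline{\mathbb{CH}}{}^2-\{0,\infty\}$ by the dilations is a closed 3-ball $\mathcal B$. We identify its boundary with the sphere $S=\{|z|^4+t^2=1\}$. The ideal boundaries of $L^+$ and $P^+$ give the pole $q_L=(0,1)$ and the point $q_P=(1,0)$ of the equator $t=0$.

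Orthogonal projection onto $L$ extends continuously to the closed ball. Away from $\partial L$ it is a closed disc bundle over $L$, and each point of $\partial L$ is its own fiber. The same holds for $P$.

Let $U_L\subset\mathcal B$ be the set of points that project to $L^+$ at distance more than $R$ from $A$, together with $q_L$. Define $U_P$ in the same way. As $R\to\infty$ these sets shrink to $q_L$ and $q_P$. Fix $R$ so that their closures are disjoint.

Each of the two sets is cut off by a properly embedded disc, so $\mathcal B-(U_L\cup U_P)\cong D^2\times I$. For $\ell>0$ let $Z$ be the preimage of this region, divided by $\delta_\ell$. Then $Z$ is a disc bundle over an annulus. We choose its fibration to be dilation invariant and to agree at the two ends with the two orthogonal projections.

**2.2. The bundle.** Let $\Sigma_1$ and $\Sigma_2$ be compact oriented surfaces of curvature $-4$ and $-1$, and of genus $2p+1$ and $p-1$. Each has two geodesic boundary curves of length $\ell$. By the collar lemma we can take $\ell$ so small that these curves have disjoint collars of width $R+3$.

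Let $\pi_1\Sigma_2$ act on $\mathbb{CH}^2$ through $SO(2,1)^0$, preserving $P$. Let $\pi_1\Sigma_1$ act preserving $L$. The second action may be twisted by a character that rotates the normal bundle of $L$. By Gauss–Bonnet the normal holonomies of the two boundary curves have product $e^{\pi i\chi(\Sigma_1)}=1$. So we can make both of them trivial. Then all four boundary elements are conjugate to $\delta_{\pm\ell}$.

Let $V_i$ be the closed disc bundle, given by orthogonal projection, over $\Sigma_i$ minus its $R$-collars. Identify each collar, preserving orientation, with a neighborhood of the boundary in $L^+/\delta_\ell$ or $P^+/\delta_\ell$. This glues $V_1$ to $V_2$ through two copies of $Z$. The result $\overline W$ is Kleinian, and it is a disc bundle over a closed orientable surface $\Sigma$ with
$$\chi(\Sigma)=-2(2p+1)-2(p-1)=-6p .$$

We compute the Euler number using dilation invariant framings on the necks. These are parallel along the boundary geodesics. The necks contribute nothing. The piece $V_1$ contributes $\chi(\Sigma_1)/2$. The piece $V_2$ contributes $-\chi(\Sigma_2)$, because $J$ identifies the normal bundle of $P$ with its tangent bundle and reverses orientation. The total is $-(2p+1)+2(p-1)=-3$.

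**2.3. Transverse circles.** We construct a fibration of $\partial\overline W$ by circles transverse to the contact structure. The circle fibration of this manifold is unique up to isotopy [W], so this will prove 2.0.1.

Write the points of $(\mathbb C\times\mathbb R)-\{0\}$ as $\delta_s(q)$ with $q\in S$. Then $\alpha=e^{2s}(2t\,ds+\kappa)$, where $\kappa=\alpha|_S$ and $t$ is now a function on $S$. A curve $(s(\tau),c(\tau))$ is positively transverse exactly when
$$2t\,s'+\kappa(c')>0. \tag{2.3.1}$$
The dilation field is tangent to the contact structure exactly over the equator. There $\kappa=dt+d\phi$.

*Step 1. The complex piece.* The fibers are the circles on which $|z|$ and $t$ are constant. Oriented by $\phi$, they are positively transverse. They project to circles of latitude around $q_L$. We orient all circles on $S$ that separate $q_L$ from $q_P$ coherently with these.

*Step 2. The real piece.* The group $H=SO(2,1)^0$ acts simply transitively on $\partial\mathbb{CH}^2-\partial P$. We identify the two. The contact structure is the kernel of a left invariant form $\alpha_H$, a positive multiple of $\alpha$. The fibers are the cosets $gK$ of a maximal compact subgroup. They bound real planes, so they are Legendrian: $\alpha_H(\mathfrak k)=0$.

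Let $Q\in\mathfrak h$ generate the dilations. On the coset $g_0K$, the value of $\alpha_H$ on the dilation field is
$$k\longmapsto\alpha_H\big(\mathrm{Ad}(k^{-1})\mathrm{Ad}(g_0^{-1})Q\big).$$
This is a trigonometric polynomial of degree one. Its mean is zero because $\alpha_H(\mathfrak k)=0$. It is not identically zero, because $\mathrm{Ad}(g_0^{-1})Q\notin\mathfrak k$. So it has exactly two zeros, both simple.

The dilations act freely on $H/K$. Therefore the fibers project to embedded circles that foliate a punctured neighborhood of $q_P$. By the last paragraph each of them crosses the equator twice, transversally.

Now replace $K$ by a nearby conjugate $K'$. The generators of the conjugates of $K$ form a hyperboloid, and $\alpha_H$ has nonzero derivative on it at the generator of $K$. So we can choose $K'$ with the cosets $gK'$ positively transverse, for the orientation fixed in Step 1.

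The new fibration is $H$-invariant, so it descends to the part of $\partial\overline W$ over $\Sigma_2$. For $K'$ close to $K$, the new fibers at distance between $R$ and $R+3$ from $A$ still project to circles that cross the equator twice, transversally.

*Step 3. A foliation of the annulus.* Let $\mathcal A\subset S$ be the annulus between the projections of a fiber from Step 1 and a fiber from Step 2, both in the collars. Near $\partial\mathcal A$ we are given a foliation by circles. The equator meets $\mathcal A$ in one arc, with both ends on the boundary circle around $q_P$.

Such an arc is unique up to isotopy. So the foliation extends to a foliation of $\mathcal A$ by circles with a single tangency to the arc. The tangent leaf lies in the closed upper hemisphere and encloses $q_L$. Hence $\phi'>0$ and $t'=0$ at the tangency.

We next arrange that
$$\kappa(c')>0\quad\text{wherever a leaf }c\text{ meets the equator.} \tag{2.3.2}$$
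Apply a diffeomorphism that preserves $t$, fixes the equator pointwise, and has derivative $(\phi',t')\mapsto(\phi'+b\,t',t')$ along it. Condition (2.3.2) becomes $\phi'+t'+b\,t'>0$.

This condition is convex in $b$. It can be satisfied wherever $t'\neq0$, and it holds at the tangency for every $b$. Near the ends of the arc it holds with $b=0$, by (2.3.1). A partition of unity gives a function $b$ that vanishes near the ends, and the diffeomorphism can be supported in the interior of $\mathcal A$.

*Step 4. Lifting the leaves.* We claim that each leaf $c$ has a periodic function $s$ satisfying (2.3.1). Equivalently, there is a function $w$ with $2tw+\kappa(c')>0$ and $\oint w=0$.

Suppose $c$ misses the equator. Since it separates $q_L$ from $q_P$, it lies in the open upper hemisphere. There $w$ exists as soon as $\oint_c\kappa/2t>0$. The form $ds+\kappa/2t$ is contact, so $d(\kappa/2t)$ is an area form on that hemisphere. By Stokes' theorem the integral has the same sign as for a circle of latitude, which is positive.

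Suppose $c$ meets the equator. By (2.3.2) and a partition of unity, some $w$ satisfies the inequality. Take an interval on which $t>0$ and which ends at a zero of $t$. On it the constraint is $w>-\kappa(c')/2t$, and the right side has integral $-\infty$. So $\oint w$ can be given any real value. This proves the claim.

Condition (2.3.1) is open and convex in $s$. A partition of unity in the leaf parameter gives lifts that depend smoothly on the leaf and agree with the given fibers near $\partial\mathcal A$. Their images under the dilations fiber the boundary of each neck by transverse circles. Together with Steps 1 and 2 this gives the required fibration. ∎

## Section 3. Filling Branched Tubes.

We use the following result of Giroux [Gi, Section 3]; see also [Ho].

**Theorem 3.0.1.** *Let $Y$ be the oriented boundary of a disc bundle of negative Euler number over a closed orientable surface of genus at least two. Any two positive contact structures on $Y$ transverse to the fibers are isotopic as plane fields.*

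A branched cover of a tube is not unique, since the root $\lambda$ in 1.1 can be twisted by a flat bundle. The next lemma controls this ambiguity on all finite covers at once.

**Lemma 3.0.2.** *Let $D_0$ be a closed oriented Riemannian surface. There are constants $C_j$ with the following property. For every finite cover $D\to D_0$, every class in $H^1(D;\mathbb R/2\pi\mathbb Z)$ is represented by a closed 1-form $a$ with $\|a\|_{C^j}\le C_j$ for all $j$.*

**Proof.** Lift a fixed triangulation of $D_0$ to $D$. After division by $2\pi$, the class is given by a 1-cochain $b_0$ with values in $[0,1]$ whose coboundary is integral.

The coboundary matrix is the incidence matrix of the oriented dual graph, so it is totally unimodular. The system $\delta b=\delta b_0$, $0\le b\le1$ has a real solution, and therefore an integral solution $b$. Then $b_0-b$ is a real cocycle, bounded by 1 and congruent to $b_0$ modulo $\mathbb Z$.

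Let $\{\varphi_u\}$ be the lift of a fixed smooth partition of unity subordinate to the open stars of the vertices. Take the Whitney form
$$a=2\pi\sum_{\text{edges }uv}(b_0-b)(uv)\,(\varphi_u\,d\varphi_v-\varphi_v\,d\varphi_u).\qquad∎$$

**Proposition 3.0.3.** *Let $D_0$ be as in 1.1, with $\chi(D_0)$ divisible by $6p$, and let $\epsilon>0$. There is $R$ with the following property. Let $D\to D_0$ be any finite cover and let $\lambda$ be any $p$-th root of its normal bundle. Then the total space of $\lambda$ has a smooth $\epsilon$-complex hyperbolic metric that equals (1.1.1) for $r\ge R$.*

**Proof.** Fix a $p$-th root $\lambda_0$ of the normal bundle of $D_0$. Let $(Y_0,\theta_0)$ be its unit circle bundle, with the contact form of 1.1.

Let $\overline W_0$ be a cover of the manifold in 2.0.1, of degree $|\chi(D_0)|/6p$. It is a disc bundle of Euler number $\chi(D_0)/2p$ over a surface diffeomorphic to $D_0$. So it is isomorphic to the disc bundle of $\lambda_0$.

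Both boundary contact structures are positive and transverse to the fibers. By 3.0.1 there is a contactomorphism $\partial\overline W_0\to Y_0$ isotopic to a bundle isomorphism. We use it to identify the two boundaries. By 1.2.1 the interior of $\overline W_0$ has an end of type $(\theta_0,\gamma_W)$. All these data are now fixed.

Pull them back to $D$, obtaining $(Y,\theta)$ and a cover $W'$ of the interior of $\overline W_0$. The bundle $\lambda\otimes\lambda_0^{-1}$ is flat. By 3.0.2 we can identify $\lambda$ with the pullback of $\lambda_0$ so that its contact form is $\theta+a$. Here $a$ is a closed form on $D$ with bounds independent of $D$ and $\lambda$.

The forms $\theta_s=\theta+sa$ all have differential $d\theta$. Define vector fields $V_s$ by
$$\theta_s(V_s)=0,\qquad \iota_{V_s}d\theta=-a .$$
Their time-one flow $f$ satisfies $f^*(\theta+a)=\theta$, and it has uniformly bounded derivatives of each order. So $f$ turns (1.1.1) into an end of type $(\theta,f^*\gamma)$, with uniform bounds.

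Apply 1.3.1 to the end of $W'$ and this end. The resulting $R_2$ is independent of $D$ and $\lambda$. We obtain an $\epsilon$-complex hyperbolic metric on $W'$ that is isometric to (1.1.1) for $r\ge R_2$.

The identification of the ends is isotopic to an isomorphism of circle bundles. So it extends to a diffeomorphism of $W'$ onto the total space of $\lambda$. ∎

## Section 4. Proof of the Main Theorem.

**4.1. Arithmetic ball quotients.** Let $E\subset\mathbb C$ be a CM field whose maximal real subfield $F$ is not $\mathbb Q$. Choose $a\in\mathcal O_F$ positive, with all its other conjugates negative. Consider
$$h=|z_1|^2+\dots+|z_n|^2-a|z_0|^2 .$$
For $m\ge3$ let $\Gamma(m)$ be the principal congruence subgroup of level $m$ in $U(h,\mathcal O_E)$. It is torsion free and acts freely and cocompactly on $\mathbb{CH}^n$. Such lattices are said to be of *simple type*. For $1\le i\le n$ let $H_i$ be the complex hyperplane orthogonal to the basis vector $e_i$.

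**Lemma 4.1.1.** *Let $g\in\Gamma(m)$. Then one of the following holds:*

*(a) $i=j$ and $ge_i=e_i$;*

*(b) $i\ne j$, and $gH_i$ meets $H_j$ orthogonally;*

*(c) the distance from $gH_i$ to $H_j$ is at least $\operatorname{arccosh}(m-1)$.*

**Proof.** The number $y=h(ge_i,e_j)-\delta_{ij}$ lies in $m\mathcal O_E$. At the other archimedean places $h$ is definite, so there $|y|\le2$. If $y\neq0$, taking the norm gives $|y|\ge m$ at the given place. Then the distance is $\operatorname{arccosh}|h(ge_i,e_j)|$, which gives (c).

If $y=0$ and $i\ne j$ we have (b). If $y=0$ and $i=j$, equality in the Cauchy–Schwarz inequality at a definite place gives (a). ∎

The branched covers are supplied by Stover and Toledo [ST].

**Theorem 4.1.2.** *Let $X$ be a compact quotient of $\mathbb{CH}^n$, $n\ge2$, by a torsion-free congruence lattice of simple type. Let $D\subset X$ be a smooth totally geodesic divisor, and let $p\ge2$. Then some finite unramified cover $X'\to X$ has a $p$-fold cyclic cover branched along the full preimage of $D$.*

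**4.2. The metric.** Take $n=2$. Let $\Delta(m)$ be the stabilizer of $H_1$ in $\Gamma(m)$, and put $D(m)=\Delta(m)\backslash H_1$.

Let $q$ be a prime. The groups $\Delta(3q^j)$ are infinite and have trivial intersection. For $j\ge1$ their successive quotients are $q$-groups. So their indices in $\Delta(3)$ are divisible by arbitrarily high powers of $q$. Hence there is $m_0$ with $\chi(D(m_0))$ divisible by $6p$.

Let $R$ be given by 3.0.3 for $D_0=D(m_0)$. Choose a multiple $m$ of $m_0$ with $\operatorname{arccosh}(m-1)>2R+2$. By 4.1.1 the curve $D(m)$ embeds in $X=\Gamma(m)\backslash\mathbb{CH}^2$, with a normal neighborhood of width $R+1$.

Let $N\to X'\to X$ be as in 4.1.2, and let $D\subset X'$ be the preimage of $D(m)$. Each component of $D$ is a finite cover of $D_0$. The components have disjoint normal neighborhoods of width $R+1$.

Over each of these neighborhoods, $N$ is a branched tube as in 1.1. Give it the metric of 3.0.3, and give the rest of $N$ the pulled back complex hyperbolic metric. The two agree for $R\le r<R+1$. This proves (i) and (ii).

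**4.3. The topology.** We have $\chi(X')=3\sigma(X')>0$ and $D^2=\chi(D)/2<0$. The standard formulas for cyclic branched covers give
$$\chi(N)=p\,\chi(X')-(p-1)\chi(D),\qquad \sigma(N)=p\,\sigma(X')-\frac{p^2-1}{3p}\,D^2 .$$
Thus $\sigma(N)>0$ and
$$\chi(N)-3\sigma(N)=\frac{(p-1)^2}{2p}\,|\chi(D)|>0 .$$
This is (iii). As $m$ grows, $\chi(N)$ tends to infinity, so there are infinitely many homotopy types. ∎

**4.4. Proof of the Addendum.** Suppose the deck group acts isometrically. Then each component $C$ of its fixed set is totally geodesic, so the tangent planes of $C$ are invariant under the curvature tensor.

In $\mathbb{CH}^2$ the invariant planes are the complex ones and the totally real ones. For these, the ratio of normal curvature to Gauss curvature has absolute value $1/2$ and $1$ respectively. By compactness of the Grassmannian, if $\epsilon_0$ is small then this ratio has absolute value greater than $1/3$ along $C$. In particular its sign is constant. Integration gives $|C^2|>|\chi(C)|/3$. But $C^2=\chi(C)/2p$, a contradiction. ∎

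## Section 5. Proof of Theorem A.

**5.1. The orbifolds.** In 4.1 take $E=\mathbb Q(e^{2\pi i/k})$ with $k$ large, and $\Gamma=\Gamma(1000)$. By 4.1.1, two distinct hyperplanes of the form $gH_i$, $g\in\Gamma$, are orthogonal or at distance more than 7. We call $gH_i$ a *mirror of type $i$*.

Let $\Theta\cong(\mathbb Z/k)^n$ be the group that multiplies $e_1,\dots,e_n$ by $k$-th roots of unity. It normalizes $\Gamma$. Put
$$\Lambda=\Gamma\rtimes\Theta,\qquad X=\Gamma\backslash\mathbb{CH}^n,\qquad \mathcal O=\Lambda\backslash\mathbb{CH}^n=X/\Theta .$$
Every mirror is fixed by a complex reflection of order $k$ in $\Lambda$.

Let $d=(d_1,\dots,d_n)$ with $d_i\in\{k,k+1,\dots,k+n\}$, and put $\beta_i=k/d_i$. Define $\mathcal O_d$ by changing the order along the mirrors of type $i$ from $k$ to $d_i$. The underlying space is unchanged.

Explicitly, the stabilizer of a point injects into $\Theta$, so it is abelian. It preserves each mirror through the point. Diagonalize it in ball coordinates in which these mirrors are $z_i=0$, $i\in I$. The new chart has coordinates $w_i$ with $w_i^{d_i}=z_i^k$ for $i\in I$, and $z_j$ for $j\notin I$. Its local group consists of all lifts of the induced action on the functions $z_i^k$ and $z_j$.

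**5.2. A Kähler metric.** Fix a smooth function $c$ that equals 1 on $[0,\frac12]$ and 0 on $[1,\infty)$. Put $\psi_i(t)=c(t)(t^{\beta_i}-t)$. For $z\in\mathbb C^{n+1}$ with $h(z,z)<0$, and $s\in\mathbb R$, let
$$\mathcal F(z,s)=s+e^sh(z,z)+\sum_{i=1}^n\sum_{v\in\Gamma e_i}\psi_i\big(e^s|h(z,v)|^2\big).$$
Substitute $s=u-\log|h(z,z)|$. The argument of $\psi_i$ becomes $e^u$ times $\sinh^2$ of the distance to the mirror $v^\perp$.

For $|u|\le\frac12$ only mirrors within distance 2 contribute. These are mutually orthogonal, so there are at most $n$ of them. Their terms, and the first two $u$-derivatives of these terms, tend to zero uniformly as $k\to\infty$. The remaining part is $u-e^u-\log|h(z,z)|$.

So for $k$ large $\mathcal F(z,\cdot)$ has a unique critical point with $|u|\le\frac12$, and it is nondegenerate. Let $\Phi(z)$ be the critical value. It is $\Lambda$-invariant, and $\Phi(\mu z)=\Phi(z)-\log|\mu|^2$ for $\mu\in\mathbb C^*$. Therefore $\omega=i\partial\bar\partial\Phi$ is a closed $(1,1)$-form on the complement of the mirrors in $\mathcal O$.

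**Lemma 5.2.1.** *For $k$ large, $\omega$ extends to a Kähler form on $\mathcal O_d$. Every point has a local chart of uniform size in which $\omega$ tends to $-i\partial\bar\partial\log(1-|z|^2)$ in $C^\infty$, uniformly as $k\to\infty$.*

**Proof.** Fix a point of $\mathbb{CH}^n$. The mirrors within distance 3 of it are mutually orthogonal. Choose ball coordinates in which they are $z_i=0$, $i\in I$, and the point lies in a fixed compact set. Only these mirrors contribute on the unit ball about the point.

Put $G_i(\tau)=\tau^{1/\beta_i}+\psi_i(\tau^{1/\beta_i})$. This function equals $\tau$ for small $\tau$. So it is smooth in $(\tau,\beta_i)$ down to $\tau=0$, and it is the identity when $\beta_i=1$. In the coordinates $(w_i,z_j)$ we have
$$\mathcal F=s-e^s\Big(1-\sum_{j\notin I}|z_j|^2\Big)+\sum_{i\in I}G_i\big(e^{\beta_is}|w_i|^2\big).$$
This depends smoothly on all variables, including $\beta$, and it involves $k$ only through $\beta$. By the implicit function theorem the same is true of $\Phi$. At $\beta=(1,\dots,1)$ the critical value is
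$$-1-\log\Big(1-\sum|w_i|^2-\sum|z_j|^2\Big).$$
Since $\beta_i\to1$ as $k\to\infty$, the lemma follows. ∎

**5.3. The Einstein metric.** By 5.2.1 the form $\omega_1=-\mathrm{Ric}(\omega)/(n+1)$ is $C^\infty$ close to $\omega$. Consider the equation
$$\log\frac{(\omega_1+i\partial\bar\partial\varphi)^n}{\omega^n}-(n+1)\varphi=0 .$$
A solution gives a Kähler–Einstein form $\omega_1+i\partial\bar\partial\varphi$.

We use Hölder norms in the charts of 5.2.1. At $\varphi=0$ the left side tends to zero in $C^{2,1/2}$ as $k\to\infty$. Its linearization is $\Delta_{\omega_1}-(n+1)$, which is invertible. The maximum principle and the local Schauder estimates bound the inverse, from $C^{2,1/2}$ to $C^{4,1/2}$, independently of $k$.

By the inverse function theorem there is a solution $\varphi$ that tends to zero in $C^{4,1/2}$. After the constant rescaling required by our normalization, the metric is $\epsilon$-complex hyperbolic for $k$ large and all $d$.

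**5.4. Chern numbers.** The real cohomology of the underlying space of $\mathcal O_d$ is $H^*(X)^\Theta$, and integration over it is $k^{-n}\int_X$.

Let $D_i$ be the class of the image of $H_i$ in $X$. Let $x=c_1(K_X)/(n+1)$, which is a Kähler class. The normal bundle of $D_i$ has first Chern class $-x$, so $D_i^2=-xD_i$.

The divisors $D_i$ meet transversally, and all of them contain the image of the origin. Let $\mathbf a=(a_1,\dots,a_n)$ be a multi-index of total degree $n$ with support $I$. Then
$$\int_XD^{\mathbf a}=\pm\int_Xx^{n-|I|}\prod_{i\in I}D_i\neq0. \tag{5.4.1}$$

The logarithmic cotangent bundles of $\mathcal O$ and $\mathcal O_d$ along the mirrors agree, since $d_i\,dw_i/w_i=k\,dz_i/z_i$. More precisely, they have the same pullback to the orbifold with orders $kd_i$. The reduced divisor $w_i=0$ has class $\beta_iD_i$. The two residue sequences therefore give
$$\mathrm{ch}(T\mathcal O_d)=(n+1)e^{-x}-1+\sum_i\big(e^{\beta_iD_i}-e^{D_i}\big).$$
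So the power sums of the Chern roots are
$$s_j=(n+1)(-x)^j+\sum_i(\beta_i^j-1)D_i^j .$$

The numbers $s_\mu=\int s_{\mu_1}s_{\mu_2}\cdots$, for partitions $\mu$ of $n$, form a basis of the Chern numbers. Each is a polynomial of degree at most $n$ in $\beta$. Its part of degree $n$ is
$$k^{-n}\int_XP_\mu(\beta_1D_1,\dots,\beta_nD_n),$$
where $P_\mu$ is the product of power sums in $n$ variables. By (5.4.1) this part is obtained from $P_\mu(\beta)$ by multiplying each monomial by a nonzero constant that does not depend on $\mu$. The polynomials $P_\mu$ are linearly independent. Hence so are the polynomials $s_\mu(\beta)$.

Each $\beta_i$ takes $n+1$ distinct values as $d$ varies. A polynomial of degree at most $n$ that vanishes on this grid is zero. So no nontrivial combination of the $s_\mu$ vanishes on all the orbifolds $\mathcal O_d$. ∎
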